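\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand\R{{\mathbf{R}}}
\newcommand\Z{{\mathbf{Z}}}
\newcommand\Ex{{\mathbb{E}}}
\newcommand\Du{{\mathcal{D}}}
\newcommand\En{{\mathcal{E}}}
\newcommand\Cr{{\mathcal{C}}}
\newcommand\dist{{\operatorname{dist}}}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\begin{document}

\title[Scattering for fifth order gKdV]{Large data scattering for the defocusing fifth order generalised KdV equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{35Q53}

\begin{abstract}
We study the defocusing equation $u_t=(u_{xxxx}+|u|^{p-1}u)_x$ on the line. For the mass-critical power $p=9$ we prove global well-posedness and scattering for arbitrary data in $L^2$. For every real $p>9$ we prove scattering for arbitrary data in the energy space $H^2$. The monotonicity formula behind the corresponding third order results can fail for this equation. We show that it is restored by averaging in time, because a fractional \emph{time} derivative of order $4/5$ has a sign when tested against the nonlinearity.
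\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the defocusing fifth order generalised Korteweg--de Vries equation
\begin{equation}\label{eq}
\partial_t u=\partial_x\big(\partial_x^4u+f(u)\big),\qquad f(u):=|u|^{p-1}u,
\end{equation}
for a real-valued function $u$ on $\R\times\R$. The flow conserves the mass and the energy
$$M(u):=\int_\R u^2\,dx,\qquad E(u):=\int_\R \frac12u_{xx}^2+\frac1{p+1}|u|^{p+1}\,dx,$$
and is invariant under translations, the reflection $u(t,x)\mapsto u(-t,-x)$, and the scaling
$$u(t,x)\mapsto\lambda^{4/(p-1)}u(\lambda^5t,\lambda x).$$
The scaling preserves the mass when $p=9$. We assume throughout that $p\ge9$.

\subsection{Scattering}

Let $S(t):=e^{t\partial_x^5}$. A global solution \emph{scatters} in a space $H$ if there are $u_\pm\in H$ with $\|u(t)-S(t)u_\pm\|_H\to0$ as $t\to\pm\infty$. For small data this is a perturbative consequence of dispersive estimates such as those in \cite{kpv}. The problem is to decide whether all large solutions scatter.

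For dispersion of order at most three, much is known. Dodson \cite{dodson} proved scattering in $L^2$ for the defocusing mass-critical gKdV equation, following the reduction of Killip, Kwon, Shao and Visan \cite{kksv}. Farah, Linares, Pastor and Visciglia \cite{flpv} treated supercritical odd powers in the energy space. Energy space scattering was then obtained for generalised Benjamin--Ono equations by Kim and Kwon \cite{kk}, and for their dispersion generalised versions by Campos, Linares and Santos \cite{cls}. The focusing mass-critical gKdV equation below the ground state was recently settled by Zhang, Liu and Li \cite{zll}. We know of no such large data theorem for a KdV-type equation with higher order dispersion. We settle the problem for \eqref{eq} at the critical power and at all supercritical powers.

\begin{theorem}[Mass-critical scattering]\label{main1}
Let $p=9$. For every real $u_0\in L^2(\R)$ there is a unique global solution $u\in C^0_tL^2_x\cap L^{10}_tL^\infty_x$ of \eqref{eq} with $u(0)=u_0$. It depends continuously on $u_0$, scatters in $L^2$, and obeys
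$$\|u\|_{L^{10}_tL^\infty_x(\R\times\R)}\le C(M(u_0)).$$
If $u_0\in H^2(\R)$, then $u$ scatters in $H^2$.
\end{theorem}

\begin{theorem}[Mass-supercritical scattering]\label{main2}
Let $p>9$ be real and $q:=5(p-3)/3$. For every real $u_0\in H^2(\R)$ the global solution of \eqref{eq} with $u(0)=u_0$ scatters in $H^2$, and obeys
$$\|u\|_{L^q_tL^\infty_x(\R\times\R)}\le C\big(p,M(u_0)+E(u_0)\big).$$
\end{theorem}

\subsection{Averaged monotonicity}

Write $w:=u_{xxxx}+f(u)$, let $\rho:=u^2$ and $e:=\frac12u_{xx}^2+\frac1{p+1}|u|^{p+1}$, and introduce the currents
\begin{align*}
j&:=5u_{xx}^2+\frac{2p}{p+1}|u|^{p+1},\\
k&:=\frac12w^2+2u_{xxxx}w=\frac52u_{xxxx}^2+3u_{xxxx}f(u)+\frac12f(u)^2.
\end{align*}
Sufficiently regular solutions then satisfy
\begin{align}
\rho_t&=\partial_x\big[j-5(u_x^2)_{xx}+\rho_{xxxx}\big],\label{mlaw}\\
e_t&=\partial_x\big[k+(u_{xx}w)_{xx}-3(u_{xxx}w)_x\big].\label{elaw}
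\end{align}
For the third order equation, Tao \cite{tao} proved the analogue of the inequality
\begin{equation}\label{mono}
M(u)\int_\R k\,dx>E(u)\int_\R j\,dx,
\end{equation}
which forces the centres of mass and energy to separate. The defocusing scattering theorems quoted above all rest on versions of it. Its proof uses the positivity of $-\int u_{xx}f(u)\,dx$. The corresponding term $\int u_{xxxx}f(u)\,dx$ has no sign, and for large $p$ the inequality \eqref{mono} is false (Remark \ref{fails}).

We shall show that \eqref{mono} nevertheless holds on average in any statistical equilibrium, and hence that there is no such equilibrium. For non-zero $\phi\in L^2$, let $X(\phi)$ be the unique real number with
$$\int_\R\tanh(x-X(\phi))\,\phi(x)^2\,dx=0.$$
This centre is continuous on $L^2\setminus\{0\}$ and commutes with translations. If $u$ is the solution with $u(0)=\phi$, put $\Theta_t\phi:=u(t,\cdot+X(u(t)))$. This defines a continuous flow on
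$$\mathcal X:=\{\phi\in H^2(\R)\setminus\{0\}:X(\phi)=0\}.$$

\begin{theorem}[Rigidity]\label{rigid}
Let $p\ge9$. The flow $\Theta$ has no invariant Borel probability measure on $\mathcal X$.
\end{theorem}

\begin{remark}
A Fourier multiplier has a sign against monotone nonlinearities if it is a positive superposition of second differences. This is the case for $-\partial_x^2$ but not for $\partial_x^4$. On free solutions, however, $\partial_x^4$ agrees with $|\partial_t|^{4/5}$, which is such a superposition. Lemma \ref{alg} shows that, in a suitable moving frame, the remaining terms in \eqref{mono} are just large enough to pay for the exchange. Positivity of this kind for multipliers in time is classical in control theory, where it is due to O'Shea and to Zames and Falb \cite{zf}.
\end{remark}

Theorem \ref{rigid} is proved in Section \ref{rigid-sec}. In Section \ref{min-sec} we deduce Theorem \ref{main2} by the concentration compactness method of Kenig and Merle \cite{km}. In the critical case the scale of a minimal counterexample can vary in time, and we deal with this in Section \ref{crit-sec}. The division into two cases there, and the use of local smoothing in one of them, follow Dodson \cite{dodson}. In the other case we gain regularity from the Duhamel formula, in the spirit of \cite{ktv} and of the double Duhamel argument of \cite{ckstt}.

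\section{Notation and local theory}

Implicit constants in $\lesssim$ may depend on $p$ and on the $L^2$ or $H^2$ bounds in force. For $N>0$, let $P_{\le N}$ be a smooth even Fourier cutoff equal to $1$ on $|\xi|\le N$ and supported in $|\xi|\le2N$. Put $P_{>N}:=1-P_{\le N}$ and $P_N:=P_{\le N}-P_{\le N/2}$. We set
$$q:=\frac{5(p-3)}3,\qquad\sigma:=\frac q{p-2}\in\Big(1,\frac53\Big),\qquad Z(I):=L^q_t(I;C_0(\R)),$$
where $C_0$ is the space of continuous functions vanishing at infinity. If $p=9$ we write $H:=L^2$ and $\En:=M$. If $p>9$ we write $H:=H^2$ and $\En:=M+E$.

Van der Corput's lemma gives
\begin{equation}\label{vdc}
\|P_NS(t)\|_{L^1\to L^\infty}\lesssim\min(N,N^{-3/2}|t|^{-1/2}).
\end{equation}
Summing dyadically, we find that the kernel of $S(t)$ is $O(|t|^{-1/5})$, that the kernels of $\partial_xS(t)$ and $|\partial_x|S(t)$ are $O(|t|^{-2/5})$ in $C_0$, and that
\begin{equation}\label{high}
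\|P_{>N}\partial_xS(t)\|_{L^1\to L^\infty}\lesssim\min(|t|^{-2/5},N^{-1/2}|t|^{-1/2}).
\end{equation}
The $TT^*$ method and the Hardy--Littlewood--Sobolev inequality now yield
\begin{equation}\label{str}
\|S(t)\phi\|_{L^{10}_tL^\infty_x}+\||\partial_x|^{1/2}S(t)\phi\|_{L^5_tL^\infty_x}\lesssim\|\phi\|_2.
\end{equation}
We deduce that
\begin{equation}\label{inverse}
\|S(t)\phi\|_{Z(\R)}\lesssim
\begin{cases}
\|\phi\|_2^{10/q}\|S(t)\phi\|_{L^\infty_{t,x}}^{1-10/q},&p>9,\\[2pt]
\|\phi\|_2^{1/2}\big(\sup_NN^{-1/2}\|P_NS(t)\phi\|_{L^\infty_{t,x}}\big)^{1/2},&p=9.
\end{cases}
\end{equation}
The first bound is H\"older's inequality. For the second, call the supremum $A$, put $B(t):=\||\partial_x|^{1/2}S(t)\phi\|_\infty$, and sum $\|P_NS(t)\phi\|_\infty\lesssim\min(N^{1/2}A,N^{-1/2}B(t))$ over dyadic $N$. In both cases the right-hand side is $O(\|\phi\|_H)$.

Write $\Du_{t_0}F(t):=\int_{t_0}^tS(t-s)\partial_xF(s)\,ds$. Since $1/\sigma-1/q=3/5$, the Hardy--Littlewood--Sobolev inequality also gives
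\begin{equation}\label{duh}
\Big\|\int_\R\|S(t-s)\partial_xF(s)\|_\infty\,ds\Big\|_{L^q_t}\lesssim\|F\|_{L^\sigma_tL^1_x}.
\end{equation}
For $u,v$ bounded in $L^2$ we have
\begin{equation}\label{diff}
\|f(u)-f(v)\|_1\lesssim(\|u\|_\infty+\|v\|_\infty)^{p-3}\|u-v\|_\infty.
\end{equation}

\begin{lemma}[Stability]\label{stab}
Let $t_0\in I$. Suppose that $u,v$ are bounded by $B$ in $L^\infty_tL^2_x(I\times\R)$, that $\|v\|_{Z(I)}\le B$, and that $u\in Z(J)$ for all compact $J\subset I$. If
$$\epsilon:=\|(u-\Du_{t_0}f(u))-(v-\Du_{t_0}f(v))\|_{Z(I)}$$
is small enough depending on $B$, then $\|u-v\|_{Z(I)}\le C(B)\epsilon$.
\end{lemma}

\begin{proof}
By symmetry we consider $t\ge t_0$. Split this range into $O_{B,\eta}(1)$ consecutive intervals $I_i$ with $\|v\|_{Z(I_i)}\le\eta$. By \eqref{duh} and \eqref{diff}, the norms $a_i:=\|u-v\|_{Z(I_i\cap[t_0,T])}$ satisfy
$$a_i\le\epsilon+C_B\sum_{l\le i}(\eta+a_l)^{p-3}a_l.$$
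Fix $\eta$ small in terms of $B$, and use continuity in $T$ and induction on $i$.
\end{proof}

By a \emph{solution} on $I$ we mean a function $u\in C(I;H)$, locally in $Z$, such that $u=S(t-t_0)u(t_0)+\Du_{t_0}f(u)$. We take the following facts from the classical energy method \cite{bs,kato,abfs}, which uses only the skew-adjointness of the dispersive term. Equation \eqref{eq} is locally well-posed in $H^2$, with continuous dependence on the data; $H^7$ regularity persists; and $M,E$ are conserved. In particular $H^2$ solutions are global.

When $p=9$ we also need a local theory in $L^2$. Given $\phi\in L^2$, choose $I\ni0$ with $\|S(t)\phi\|_{Z(I)}$ small, and approximate $\phi$ in $L^2$ by $H^2$ data. By Lemma \ref{stab} the corresponding solutions are small and Cauchy in $Z(I)$. By \eqref{diff} and the Duhamel formula they also converge weakly in $L^2$ at each time. The limit $u$ is weakly continuous, obeys the Duhamel formula, and has $M(u(t))\le M(\phi)$. Approximating $u(t_1)$ instead of $u(0)$ produces the same $u$, by Lemma \ref{stab}. Hence $M(u(t))\le M(u(t_1))$ for all $t,t_1\in I$, so mass is conserved and $u\in C(I;L^2)$.

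Lemma \ref{stab} gives uniqueness, and continuous dependence in $Z(J)$ on compact subintervals $J$ of the maximal lifespan. Continuous dependence in $C(J;L^2)$ follows: if $u_n(0)\to u(0)$ and $t_n\to t$, then $u_n(t_n)\rightharpoonup u(t)$ by the Duhamel formula, and the masses converge. Finally, if $u\in Z([0,T))$ with $T<\infty$, then $S(t-t_1)u(t_1)=u-\Du_{t_1}f(u)$ is small in $Z([t_1,T))$ for $t_1$ near $T$. It is then small on a slightly longer interval, and so $u$ extends past $T$.

\begin{lemma}[Scattering criterion]\label{scat}
Let $p\ge9$. A solution $u\in Z(\R)$ scatters in $L^2$, and also in $H^2$ if $u(0)\in H^2$.
\end{lemma}

\begin{proof}
For Schwartz $g$ we have $\|\partial_xS(s)g\|_\infty\lesssim_g(1+|s|)^{-2/5}\in L^{\sigma'}_s$, while $f(u)\in L^\sigma_tL^1_x$. Thus $S(-t)u(t)$ has a weak limit $u_+$ as $t\to+\infty$, and
$$u-\Du_Tf(u)=S(t)u_+-\int_T^\infty S(t-s)\partial_xf(u(s))\,ds.$$
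Let $u^T$ be the solution with $u^T(T)=S(T)u_+$. By \eqref{duh} and Lemma \ref{stab}, $u^T\to u$ in $Z(\R)$ as $T\to\infty$. So $u^T(t)\rightharpoonup u(t)$ for almost every $t$, along a sequence. This gives $M(u)\le M(u_+)$, and in the $H^2$ case also
$$E(u)\le\lim_{T\to\infty}E(S(T)u_+)=\frac12\|\partial_x^2u_+\|_2^2.$$
The norms of $S(-t)u(t)$ therefore do not exceed those of its weak limit, and the convergence is strong. The limit $t\to-\infty$ is the same.
\end{proof}

\section{Proof of the rigidity theorem}\label{rigid-sec}

Suppose that $\nu$ is an invariant probability measure on $\mathcal X$. Passing to an ergodic component, we may assume that $M$ and $E$ are almost surely constant. Let $u$ be the solution whose initial datum has law $\nu$, and write $\Ex$ for expectation. The law of any translation invariant functional of $u(t)$ is independent of $t$, and we omit the time variable from such expressions.

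We first show that
\begin{equation}\label{balance}
\Ex\int u_{xxxx}^2\,dx<\infty\qquad\text{and}\qquad M\,\Ex\int k\,dx\le E\,\Ex\int j\,dx.
\end{equation}
For large $R$ put $\omega(x):=\operatorname{sech}(x/R)$, and consider the bounded, translation invariant functional
$$V(t):=\iint\Big(\int_0^{x-y}\omega\Big)e(t,x)\rho(t,y)\,dx\,dy.$$
The weight $m:=\omega*\rho$ obeys $0<m\le M$ and $|\partial_x^im|\lesssim_iR^{-i}m$, and it increases pointwise to $M$ as $R\to\infty$. For $H^7$ solutions, \eqref{mlaw} and \eqref{elaw} give
\begin{align*}
V'={}&-\int mk+m_{xx}u_{xx}w+3m_xu_{xxx}w\,dx\\
&+\int e\,\big(\omega*j-5\omega''*u_x^2+\omega''''*\rho\big)\,dx.
\end{align*}
The second line is at most $E\int j+O(R^{-2})$. Since $\int mu_{xxx}^2=-\int mu_{xx}u_{xxxx}+\frac12\int m_{xx}u_{xx}^2$, the terms containing $m_x$ and $m_{xx}$ are $O(R^{-1})(1+\int mu_{xxxx}^2)$. Hence
\begin{multline*}
\int_0^1\!\!\int\Big(\frac52-\frac CR\Big)mu_{xxxx}^2+3u_{xx}(mf(u))_{xx}+\frac12mf(u)^2\,dx\,dt\\
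\le V(0)-V(1)+E\int_0^1\!\!\int j\,dx\,dt+\frac CR,
\end{multline*}
where $C$ depends only on $p$ and the $H^2$ bound. The first term on the left is lower semicontinuous in $C([0,1];H^2)$ and all the others are continuous, so the inequality holds for $H^2$ solutions. Taking expectations removes $V(0)-V(1)$. Letting $R\to\infty$, with monotone convergence in the first term and dominated convergence elsewhere, we obtain \eqref{balance}.

Next we express \eqref{balance} in terms of the spacetime spectrum of $u$. On the complex Hilbert space $\mathcal H:=L^2(\mathcal X\times\R,d\nu\,dx)$ define
$$U(t,y)G(\phi,x):=G\big(\Theta_t\phi,\ x+y-X(u(t))\big),\qquad u(0)=\phi.$$
Since $\nu$ is invariant, this is a unitary representation of $\R^2$. It is strongly continuous, as one sees by testing on bounded continuous $G$ with bounded support in $x$. The vector $\mathbf u(\phi,x):=\phi(x)$ satisfies $U(t,y)\mathbf u=u(t,x+y)$, and $U(t,y)f(\mathbf u)=f(U(t,y)\mathbf u)$.

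By the spectral theorem $U(t,y)=e^{i(t\tau+y\xi)}$ for commuting self-adjoint operators $\tau$ and $\xi=-i\partial_x$. Let $\mu$ be the joint spectral measure of the unit vector $M^{-1/2}\mathbf u$, and write $\langle\cdot\rangle$ for integration against $d\mu(\tau,\xi)$. As $-i\partial_x$ has no eigenvalues on $\mathcal H$, each line $\xi=\text{const}$ is spectrally null.

By \eqref{balance}, $\mathbf w:=\xi^4\mathbf u+f(\mathbf u)$ lies in $\mathcal H$, and \eqref{eq} reads $U(t,0)\mathbf u-\mathbf u=\partial_x\int_0^tU(s,0)\mathbf w\,ds$. Thus $\tau\mathbf u=\xi\mathbf w$ on every bounded spectral set. Setting
$$W:=\tau/\xi,\qquad L:=\xi^4,$$
we conclude that $W,L\in L^2(\mu)$ and
\begin{equation}\label{spec}
\mathbf w=W\mathbf u,\qquad f(\mathbf u)=(W-L)\mathbf u.
\end{equation}
Put
$$\kappa:=\frac{p-1}{p+1}\ge\frac45,\qquad P:=\langle W-L\rangle=\frac1M\Ex\int|u|^{p+1}\,dx>0.$$
Then
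\begin{gather*}
\frac{2E}M=\langle W\rangle-\kappa P,\qquad\frac1M\Ex\int j\,dx=\langle W+4L\rangle+\kappa P,\\
\frac2M\Ex\int k\,dx=\langle W(W+4L)\rangle.
\end{gather*}
We normalise by using $(\tau/\ell^5,\xi/\ell)$ as the spectral variables, where $\ell^4=2E/M$. This divides $W,L,P$ by $\ell^4$. We now have $\langle W-1\rangle=\kappa P$, and \eqref{balance} says that $\langle(W-1)(W+4L)\rangle\le\kappa P$. Subtracting five times the first relation gives
\begin{equation}\label{key}
\big\langle(W-1)(W+4L-5)\big\rangle+4\kappa P\le0.
\end{equation}

We now use that $f$ is increasing. For every $(t,y)$, the inner product of $U(t,y)f(\mathbf u)-f(\mathbf u)$ with $U(t,y)\mathbf u-\mathbf u$ is non-negative. By \eqref{spec} this means that
\begin{equation}\label{cos}
\big\langle(1-\cos(t\tau+y\xi))(W-L)\big\rangle\ge0\qquad\text{for all }t,y\in\R,
\end{equation}
a statement which is unaffected by the normalisation. Define
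$$\Omega:=\tau-3\xi=(W-3)\xi,\qquad
\psi(\Omega):=\begin{cases}\frac85|\Omega|,&|\Omega|\le2,\\[2pt]4|\Omega/2|^{4/5}-\frac45,&|\Omega|\ge2.\end{cases}$$
On $(0,\infty)$ the function $\psi$ is $C^1$ and concave, and $\psi'$ vanishes at infinity. As in P\'olya's criterion, we can therefore write $\psi(\Omega)=\int_2^\infty\min(|\Omega|,b)|\psi''(b)|\,db$, where
$$\min(|\Omega|,b)=\frac2\pi\int_0^\infty(1-\cos t\Omega)(1-\cos tb)\,\frac{dt}{t^2}.$$
Since $\psi(\Omega)\lesssim|W-3|^{4/5}L^{1/5}\in L^2(\mu)$, Fubini's theorem and \eqref{cos} give
\begin{equation}\label{pos}
\langle\psi(\Omega)(W-L)\rangle\ge0.
\end{equation}

What remains is an inequality in two real variables.

\begin{lemma}\label{alg}
Let $W,\xi\in\R$ with $|\xi|\ne0,1$, and let $L=\xi^4$, $\Omega=(W-3)\xi$. Then
$$D:=(W-1)(W+4L-5)+\Big(\frac{16}5-\psi(\Omega)\Big)(W-L)>0.$$
\end{lemma}

\begin{proof}
We first prove the positivity of
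$$D_0:=(W-1)(W+4L-5)+4\big(1-|\Omega/2|^{4/5}\big)(W-L).$$
Write $W=3+2y^5$ and $L=z^5$, with $y\in\R$, $z>0$, $z\ne1$. Then $|\Omega/2|^{4/5}=y^4z$, and
\begin{align*}
\tfrac14D_0&=y^4(y^6-2y^5z+2yz^5+z^6)+\Pi+2\\
&=y^4(y^2+z^2)(y^2-yz-z^2)^2+\Pi+2,
\end{align*}
where $\Pi:=2y^5-3y^4z+z^5$.

Let $y\ge0$. If $y\ge3z/2$ then $\Pi\ge0$. The same is true if $y\le z$, because $\Pi=(z-y)(z^4+z^3y+z^2y^2+zy^3-2y^4)$. If $z<y<3z/2$, then $z^2+yz-y^2\ge z^2/4$. Also $\Pi\ge-z^5/4$, since the minimum is attained at $y=6z/5$. So in this range $\frac14D_0\ge\frac18z^{10}-\frac14z^5+2>0$.

Let $y<0$. Put $s:=-y$, $r:=z/s$ and $g:=(1+r)(1+r-r^2)=1+2r-r^3$. Using $2(1+r^2)\ge(1+r)^2$ and $2+3r-r^5=2g-r(1-r^2)^2$, we get
\begin{align*}
\tfrac14D_0&=s^{10}(1+r^2)(1+r-r^2)^2-s^5(2+3r-r^5)+2\\
&\ge\tfrac12(s^5g-2)^2+s^5r(1-r^2)^2.
\end{align*}
The last expression vanishes only when $r=s=1$, which is excluded since $z\ne1$. Thus $D_0>0$.

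By concavity $\psi(\Omega)+\frac45\ge4|\Omega/2|^{4/5}$, with equality for $|\Omega|\ge2$. Hence $D\ge D_0$ if $|\Omega|\ge2$ or $W\le L$. In the remaining case put $a:=W-1$ and $d:=1-L$, so that $a+d>0$ and
$$D=a(a-4d)+\frac85\big(2-|a-2||\xi|\big)(a+d),$$
where the second term is positive. Since $a+d>0$, the first term can be negative only if $0<a<4d$, which we now assume. In particular $|\xi|<1$ and $a<4$. If $a\ge2$, then
$$D\ge a(a-4)+\frac85(4-a)a>0.$$
If $a<2$, then $|\xi|\le1-d/4$ and $d\le1$ give $2-(2-a)|\xi|\ge\frac34a+\frac12d$, and so
$$D\ge\frac{11}5a^2-2ad+\frac45d^2>0.$$
\end{proof}

The lines $|\xi|=0,1$ are $\mu$-null, so $\langle D\rangle>0$. But the left-hand side of \eqref{key} equals
$$\langle D\rangle+\Big(4\kappa-\frac{16}5\Big)P+\langle\psi(\Omega)(W-L)\rangle,$$
which is positive by \eqref{pos}. This contradiction establishes Theorem \ref{rigid}.

\begin{remark}\label{fails}
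For large $p$ one can have $\int k\,dx<0$, so \eqref{mono} fails at fixed time. Let $\epsilon:=p^{-1/2}$, and let $G$ solve $G''''=e^{-y^2/2}$ with zero Cauchy data at the origin. Put $v(x):=\chi(x)(1-x^2/2-\epsilon^3G(x/\epsilon))$, where $\chi$ is a fixed bump function with small support which equals $1$ near $0$. Then $0\le v\le e^{-x^2/2}$. As $p\to\infty$, both $v(\epsilon y)^p$ and $-\epsilon v''''(\epsilon y)$ converge to $e^{-y^2/2}$ in $L^2(dy)$. If $u$ is the positive multiple of $v$ with $\|f(u)\|_2=3\|u''''\|_2$, then $\int k\,dx=(-2+o(1))\|u''''\|_2^2$.
\end{remark}

\section{Minimal counterexamples}\label{min-sec}

Let $\En_c$ be the supremum of those levels $A$ for which all solutions with $\En\le A$ are global and uniformly bounded in $Z(\R)$. Lemma \ref{stab} with $v=0$ shows that $\En_c>0$. By Lemmas \ref{stab} and \ref{scat}, Theorems \ref{main1} and \ref{main2} follow once $\En_c=\infty$. From now on we suppose that $\En_c<\infty$. By \emph{symmetries} we mean spatial translations, together with scalings if $p=9$.

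\begin{lemma}[Compactness]\label{ps}
Let $u_n$ be solutions on intervals $I_n\ni0$ with $\En(u_n)\to\En_c$. Suppose that their $Z$ norms on $I_n\cap\{t\ge0\}$ and on $I_n\cap\{t\le0\}$ both tend to infinity (or are infinite). Then, after applying symmetries, a subsequence of $u_n(0)$ converges in $H$.
\end{lemma}

\begin{proof}
We pass to subsequences freely. By Lemma \ref{stab}, $\|S(t)u_n(0)\|_{Z(\R)}$ is bounded below. By \eqref{inverse}, after applying symmetries there are times $t_n$ such that $S(t_n)u_n(0)\rightharpoonup\phi\ne0$ in $H$. We may assume that either $t_n\to\pm\infty$ or $t_n=0$. Put $a_n:=S(-t_n)\phi$ and $b_n:=u_n(0)-a_n$. Then
\begin{equation}\label{dec}
\En(u_n)=\En(a_n)+\En(b_n)+o(1).
\end{equation}
For the quadratic terms this follows from the weak convergence. For the potential energy it is the Brezis--Lieb lemma if $t_n=0$, and follows from $\|a_n\|_{p+1}\to0$ otherwise. Since $\En(a_n)\ge M(\phi)>0$, the solutions $v_n$ with $v_n(0)=b_n$ are global and bounded in $Z(\R)$.

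If $t_n\to\pm\infty$, then $S(t)a_n\to0$ in $Z$ on the half-line $\pm t\le0$. Lemma \ref{stab}, applied to $u_n$ and $v_n$, then bounds $u_n$ on that half-line, contrary to hypothesis. So $t_n=0$ and $b_n\rightharpoonup0$. It remains to exclude the possibility that $\liminf\|b_n\|_H>0$. In that case $\En(\phi)<\En_c$ by \eqref{dec}, so the solution $v$ with $v(0)=\phi$ lies in $Z(\R)$.

We claim that $v_n\to0$ in $L^{q/2}_tL^\infty_x$ on compact sets. For compact $J$, the norm of $P_{>N}v_n$ in $L^{q/2}_tL^\infty_x(J\times\R)$ tends to zero as $N\to\infty$, uniformly in $n$. For $p>9$ this follows from the $H^2$ bound. For $p=9$, use \eqref{str} for the free part. For the Duhamel part, bound \eqref{high} by $N^{-1/4}|t|^{-9/20}\in L^2_{\mathrm{loc}}$ and use Young's inequality $L^2*L^{10/7}\subset L^5$. For fixed $N$, the equation shows that the functions $P_{\le N}v_n$ are bounded and equicontinuous. Hence $v_n$ converges to some $v_\infty\in L^\infty_tL^2_x\cap L^q_tL^\infty_x$, locally in $L^{q/2}_tL^\infty_x$ and weakly at each time.

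Since $f(v_n)$ is bounded in $L^\sigma_tL^1_x$ with $\sigma>1$, it follows that $f(v_n)\to f(v_\infty)$ in $L^1_{\mathrm{loc}}$. Testing the Duhamel formula against Schwartz functions, we obtain $v_\infty=\Du_0f(v_\infty)$. Thus $v_\infty\in Z(\R)$, and $v_\infty=0$ by Lemma \ref{stab}. This proves the claim.

Approximating $v$ in $Z(\R)$ by continuous functions of compact support, we see that $vv_n\to0$ in $L^{q/2}_tL^\infty_x(\R\times\R)$. We also have
$$\|f(v+v_n)-f(v)-f(v_n)\|_1\lesssim\|vv_n\|_\infty(\|v\|_\infty+\|v_n\|_\infty)^{p-4},$$
so the left-hand side tends to zero in $L^\sigma_t$. By \eqref{duh} and Lemma \ref{stab}, $u_n-(v+v_n)\to0$ in $Z(I_n)$. This is again contrary to hypothesis.
\end{proof}

Let $\Cr$ be the set of $\phi\in H$ with $\En(\phi)=\En_c$ whose maximal solution has infinite $Z$ norm in both time directions. It is invariant under the flow, the symmetries and reflection. It is closed by Lemma \ref{stab}, and compact modulo symmetries by Lemma \ref{ps}. It is also non-empty. Indeed, there are solutions $u_n$ with $\En(u_n)\to\En_c$ whose $Z$ norms on compact intervals tend to infinity. Place the time origin so as to split these norms evenly, and apply Lemma \ref{ps}; the limit lies in $\Cr$ by Lemma \ref{stab}.

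Suppose that $p>9$. By the continuity of $X$, the set $\Cr\cap\mathcal X$ is compact. It is non-empty and $\Theta$-invariant, so it carries an invariant probability measure by the Krylov--Bogolyubov theorem. This contradicts Theorem \ref{rigid}, and Theorem \ref{main2} follows.

\section{Proof of mass-critical scattering}\label{crit-sec}

Now let $p=9$, so that $q=10$ and $\sigma=10/7$. Define the length scale $\lambda(\phi)>0$ of a non-zero $\phi\in L^2$ by
$$\int e^{-\lambda(\phi)^2\xi^2}|\hat\phi(\xi)|^2\,d\xi=\frac12\int|\hat\phi(\xi)|^2\,d\xi.$$
It is continuous, translation invariant, and transforms as a length under scaling. Thus $\mathcal K:=\{\phi\in\Cr:\lambda(\phi)=1,\ X(\phi)=0\}$ is compact. For a solution $u$ with values in $\Cr$, put $\lambda(t):=\lambda(u(t))$, and let $x(t)$ be the unique point with
$$\lambda(t)^{1/2}u(t,x(t)+\lambda(t)\,\cdot)\in\mathcal K.$$

By compactness and continuous dependence, for each $\eta>0$ there is $\delta_0>0$ with the following property. Every interval $[t,t+\delta_0\lambda(t)^5]$ lies in the lifespan; on it $\lambda$ varies by a factor of at most $2$, $x$ varies by at most $\lambda(t)$, and the $Z$ norm is at most $\eta$. Taking $\delta:=\delta_0/32$, we may thus partition the lifespan into intervals $J_i=[t_i,t_{i+1}]$, $i\in\Z$, with $t_0=0$ and $\int_{J_i}\lambda^{-5}\,dt=\delta$. With $\lambda_i:=\lambda(t_i)$ we have
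$$|J_i|\sim\delta\lambda_i^5,\qquad\frac12\le\frac{\lambda_{i+1}}{\lambda_i}\le2,\qquad\|u\|_{Z(J_i)}\le\eta.$$

We may choose $u$ so that
\begin{equation}\label{lower}
\lambda(t)\ge1\qquad\text{for all }t\ge0\text{ in the lifespan.}
\end{equation}
To see this, start with any solution in $\Cr$, and take a point where $\lambda$ attains its minimum on $[t_{-n},t_n]$. At least $n$ of the intervals $J_i\subset[t_{-n},t_n]$ lie on one side of this point, and after a reflection they lie in its future. Move the point to time zero, normalise the datum to lie in $\mathcal K$, and take a limit as $n\to\infty$.

Fix such a solution. We distinguish two cases, according to whether or not there is a constant $C_0$ such that
\begin{equation}\label{fast}
\int_J\lambda(t)^{-4}\,dt\le C_0\sup_J\lambda
\end{equation}
for all compact intervals $J$ in the lifespan.

\subsection{Slowly varying scale}

Suppose that \eqref{fast} fails. We shall construct a measure forbidden by Theorem \ref{rigid}. There are intervals $I_n=[a_n,b_n]$ with
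$$R_n:=\int_{I_n}\lambda^{-4}\,dt,\qquad R_n/\sup_{I_n}\lambda\to\infty.$$
Summing over the $J_i$ (with $\eta=1$, say), we see that $|x(t)-x(a_n)|\lesssim R_n$ on $I_n$. Also $|I_n|\le R_n\sup_{I_n}\lambda^4\le R_n^5$ for large $n$.

We use Kato's local smoothing argument \cite{kato}. Integrate \eqref{mlaw} against a primitive of $\omega:=\operatorname{sech}((x-x(a_n))/R_n)$, and absorb the $u_x^2$ term by means of $\int\omega u_x^2=-\int\omega uu_{xx}+\frac12\int\omega''u^2$. This gives
$$\int_{I_n}\!\int\omega u_{xx}^2\,dx\,dt\lesssim R_n+R_n^{-4}|I_n|\lesssim R_n,$$
first for regular solutions and then, by lower semicontinuity, for $L^2$ solutions. Thus for some constant $C_1$ the function
$$g_n(t):=\int_{|x-x(t)|\le R_n}u_{xx}^2\,dx$$
satisfies $\int_{I_n}g_n\,dt\le C_1R_n$.

Let $s_n\in I_n$ be a point where $\int_{a_n}^t(g_n-2C_1\lambda^{-4})$ is maximal. The maximum is non-negative, so $\int_{a_n}^{s_n}\lambda^{-4}\le R_n/2$. Therefore
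$$\int_{s_n}^{b_n}\lambda^{-4}\ge\frac{R_n}2,\qquad\int_{s_n}^tg_n\le2C_1\int_{s_n}^t\lambda^{-4}\quad\text{for }s_n\le t\le b_n.$$
All these quantities scale as lengths. Move $s_n$ to time zero and normalise $u(s_n)$ to lie in $\mathcal K$; this replaces $R_n$ by $R_n/\lambda(s_n)\to\infty$. By continuous dependence and lower semicontinuity, a subsequence converges to a solution $v$ in $\Cr$ with
\begin{equation}\label{avg}
\int_0^T\|v_{xx}(t)\|_2^2\,dt\le2C_1\int_0^T\lambda(v(t))^{-4}\,dt
\end{equation}
for all $T>0$ in its lifespan.

In particular $v(t)\in H^2$ for some $t$, so $v$ is a global $H^2$ solution. The Gagliardo--Nirenberg inequality $\|v\|_{10}^{10}\lesssim\|v\|_2^8\|v_{xx}\|_2^2$ gives $\|v_{xx}(t)\|_2^2\gtrsim E(v)>0$. Consider the set
$$Y:=\{\phi\in\Cr\cap\mathcal X:E(\phi)\le E(v)\}$$
with the $L^2$ topology, on which $\Theta$ acts as a continuous flow. The function $\lambda$ is bounded below on $Y$, because $M(\phi)/2\le\lambda(\phi)^2\|\phi_x\|_2^2$. Each set $Y\cap\{\lambda\le\Lambda\}$ is compact, because $\mathcal K$ is compact and $E$ is lower semicontinuous. Hence $Y$ is locally compact.

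By \eqref{avg} there are $\Lambda,c>0$ such that, for every $T$, we have $\lambda(v(t))\le\Lambda$ on a subset of $[0,T]$ of measure at least $cT$. Translate so that $v(0)\in Y$, and let $\nu$ be a vague limit point of the measures $T^{-1}\int_0^T\delta_{\Theta_tv(0)}\,dt$ as $T\to\infty$. Its total mass lies between $c$ and $1$. It is invariant, since composition with the homeomorphism $\Theta_t$ preserves $C_c(Y)$. The $L^2$ and $H^2$ topologies define the same Borel subsets of $H^2$, so after normalising $\nu$ we contradict Theorem \ref{rigid}.

\subsection{Rapidly varying scale}

Suppose that \eqref{fast} holds. We shall show that $u$ is regular and has zero energy. For every finite run of consecutive indices we now have $\sum\lambda_i\lesssim_\delta\max\lambda_i$. So $\lambda$ cannot stay between two positive constants in either time direction. In view of \eqref{lower}, there are times $T_n^+$ tending to the forward end of the lifespan with $\lambda(T_n^+)\to\infty$. There are also times $T_n^-$ tending to the backward end with $\lambda(T_n^-)\to0$ or $\infty$. By the compactness of $\mathcal K$, for each fixed $N$ we have
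\begin{equation}\label{nowaste}
\|P_{>N}u(T_n^+)\|_2\to0,\qquad\|P_Nu(T_n^-)\|_2\to0.
\end{equation}

We also have, for $\theta\ge1$ and $\gamma>\theta/5$,
\begin{equation}\label{sum}
\sum_{l:|l-i|\ge2}\lambda_l^\theta\,\dist(J_i,J_l)^{-\gamma}\lesssim_{\delta,\theta,\gamma}\lambda_i^{\theta-5\gamma}.
\end{equation}
Indeed, in this sum $\dist(J_i,J_l)\gtrsim_\delta\max(\lambda_i,\lambda_l)^5$. The indices with $\dist(J_i,J_l)\le d$ thus form two runs on which $\lambda_l\lesssim_\delta d^{1/5}$, and the sum of $\lambda_l^\theta$ over them is $O_\delta(d^{\theta/5})$. Summing over dyadic $d\gtrsim_\delta\lambda_i^5$ gives \eqref{sum}.

Put $z_i(N):=\|P_{>N}u\|_{Z(J_i)}$, which is $O(\eta)$. Since $f(u)=u^9$, we have $P_{>N}f(P_{\le N/20}u)=0$. So \eqref{diff} gives
\begin{equation}\label{fN}
\|P_{>N}f(u)\|_{L^{10/7}_tL^1_x(J_l\times\R)}\lesssim\eta^6z_l(N/20).
\end{equation}
By H\"older's inequality, the $L^1_tL^1_x$ norm is $O(\lambda_l^{3/2}z_l(N/20))$.

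Apply the Duhamel formula to $P_{>N}u$ on $J_i$, starting from time $T_n^+$. The free term disappears as $n\to\infty$, by \eqref{nowaste} and \eqref{str}. Estimate the contribution of $J_i\cup J_{i+1}$ by \eqref{duh} and \eqref{fN}. By \eqref{high}, each $J_l$ with $l\ge i+2$ contributes
$$O\big(\lambda_i^{1/2}N^{-1/2}\dist(J_i,J_l)^{-1/2}\lambda_l^{3/2}z_l(N/20)\big).$$
Using \eqref{sum}, we arrive at
$$z_i(N)\le C\eta^6\max_{l=i,i+1}z_l(N/20)+C_\eta(N\lambda_i)^{-1/2}\sup_{l\ge i}z_l(N/20),$$
with $C$ independent of $\eta$. Fix $\eta$ so small that $2C\eta^6\le20^{-30}$.

The bounded function $\zeta(A):=\sup\{z_i(N):i\in\Z,\ N\lambda_i\ge A\}$ obeys $\zeta(A)\le C\eta^6\zeta(A/40)+O(A^{-1/2})$. By iteration, $\zeta(A)\lesssim A^{-1/2}$. By \eqref{lower}, the bounded function $b(N):=\sup_{i\ge0}z_i(N)$ obeys $b(N)\le20^{-30}b(N/20)$ for large $N$, and so $b(N)\lesssim N^{-30}$. Taking geometric means, we find that for $N\ge1$
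\begin{equation}\label{decay}
z_i(N)\lesssim\lambda_i^{-1/3}\quad(i\in\Z),\qquad z_i(N)\lesssim\lambda_i^{-1/3}N^{-10}\quad(i\ge0).
\end{equation}

Now let $t\in J_i$ with $i\ge0$, and let $N\ge80$. Express $P_Nu(t)$ by the Duhamel formula once from $T_n^+$ and once from $T_n^-$, and take the inner product of the two expressions. For $s'<t<s$ we have $|s-s'|^{-1/2}\le|s-t|^{-1/4}|s'-t|^{-1/4}$. Thus \eqref{vdc} and \eqref{nowaste} give
$$\|P_Nu(t)\|_2^2\lesssim N^{1/2}A_+A_-,\qquad A_\pm:=\int_{\pm(s-t)>0}\frac{\|P_{>N/4}f(u(s))\|_1}{|s-t|^{1/4}}\,ds,$$
where the integrals are taken within the lifespan. By \eqref{fN} and H\"older's inequality, $J_l$ contributes $O(\lambda_l^{1/4}z_l(N/80))$ to $A_\pm$ if $|l-i|\le1$. Otherwise it contributes $O(\dist(J_i,J_l)^{-1/4}\lambda_l^{3/2}z_l(N/80))$. From \eqref{decay} and \eqref{sum}, with $\theta=7/6$ and $\gamma=1/4$, we obtain
$$A_-\lesssim\lambda_i^{-1/12}\le1,\qquad A_+\lesssim N^{-10}.$$

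Hence $u(t)$ is bounded in $H^4$ for $t\ge0$. Together with \eqref{nowaste}, this implies that $\|u_{xx}(T_n^+)\|_2\to0$, and so $E(u(T_n^+))\to0$ by the Gagliardo--Nirenberg inequality. But $u$ is now known to be an $H^2$ solution, so its energy is conserved. Thus $u=0$, which contradicts $M(u)=\En_c>0$.

Both cases are impossible, so $\En_c=\infty$. The proof of Theorem \ref{main1} is complete.

\begin{remark}
The order five is borderline for our argument. The leading part $y^4(y^2+z^2)(y^2-yz-z^2)^2$ of $D_0/4$ has a double zero on each side of the characteristic curve $W=L$, so the coefficient of $|\Omega|^{4/5}$ in $\psi$ can be neither increased nor decreased. We make no claim about equations of order seven or higher.
\end{remark}

\end{document}
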